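# Ricci lower bounds across singular sets: the sharp codimension-two threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bertrand, Ketterer, Mondello and Richard characterised the compact stratified spaces that satisfy RCD(K,N). We show that their characterisation needs no compactness, and no conical structure away from the codimension-two edges. In particular, the completion of a connected Riemannian n-manifold with Ric ≥ K and balls of finite volume is RCD(K,n) as soon as the r-neighbourhood of the singular set has volume o(r²) in every ball. No doubling, Poincaré or Sobolev inequality is assumed, and o(r²) cannot be replaced by O(r²). This answers a question of Antonelli and Székelyhidi.

## 1. Introduction

Throughout, $(M,g)$ is a connected smooth Riemannian manifold of dimension $n\ge2$, without boundary and possibly incomplete. It carries the measure $m=e^{-V}\mathrm{vol}_g$, where $V\in C^\infty(M)$. Let $(X,d)$ be its metric completion and $\Sigma=X\setminus M$. We set $m(\Sigma)=0$ and assume that $m$ is finite on bounded sets. We fix $o\in M$ and write $d_F$ for the distance to a set $F$.

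Put $\mathrm{Ric}_\infty=\mathrm{Ric}+\nabla^2V$. For $K\in\mathbb R$ and $N\in(1,\infty]$, the condition $\mathrm{Ric}_N\ge K$ means that $N\ge n$ and
$$\mathrm{Ric}_\infty-\frac{dV\otimes dV}{N-n}\ge Kg\quad\text{on }M.$$
For $N=n$ this means that $V$ is constant and $\mathrm{Ric}\ge Kg$. We ask when this bound on $M$ makes $(X,d,m)$ an RCD(K,N) space.

### Previous results

- Bertrand–Ketterer–Mondello–Richard [BKMR, Theorem A] proved that a compact stratified space with an iterated edge metric is RCD(K,N) if and only if $n\le N$, $\mathrm{Ric}\ge K$ on the regular set, and the angles along the codimension-two stratum are at most $2\pi$. The metric must approach a conical model at a Hölder rate along every stratum. De Borbon–Spotti [dBS] treated conical Kähler metrics along normal crossing divisors.
- Honda [H] and Honda–Sun [HS, Theorem 1.1] allow any singular set of zero 2-capacity, but assume Lipschitz regularity of eigenfunctions or of harmonic functions.
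- Without that assumption, Honda–Sun [HS, Theorem 1.2] require that the $r$-neighbourhood of $\Sigma$ locally has measure $O(r^4)$, together with doubling and Poincaré inequalities. See also Dai–Wang–Wang–Wei [DWWW].
- For metrics on a closed manifold that are bi-Lipschitz to a smooth one, Antonelli–Székelyhidi [AS, Theorem 1.1] reached upper Minkowski codimension greater than $3-\frac1{n-1}$. Related arguments appear in [KWW, WWX]. Their threshold can be lowered by an amount depending on the bi-Lipschitz constant, and it approaches 2 as that constant tends to 1. They ask whether codimension greater than 2 always suffices [AS, Question 1.6].

### New results

**Definition (thin sets).** A *gauge* is a nondecreasing function $\ell:[0,\infty)\to[1,\infty)$. A closed set $S\subset\Sigma$ is *$\ell$-null in a ball $B$* if there are Lipschitz functions $\eta_j:X\to[0,1]$ and radii $r_j>0$ such that $\eta_j=0$ on $B\cap\{d_S<r_j\}$ and
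$$\int_B\Big(1-\eta_j+|\nabla\eta_j|^2\,\ell(|\nabla\eta_j|)\Big)\,dm\longrightarrow0 .$$
The set $S$ is *thin* if in each ball it is $\ell$-null for some gauge satisfying
$$\int_1^\infty\frac{dt}{t\,\ell(t)}<\infty. \tag{1}$$

The gauge $\ell=1$ corresponds to zero 2-capacity. The gauge $\max(1,t)^{q-2}$ corresponds to zero $q$-capacity, and it satisfies (1) for every $q>2$.

For $\alpha>0$, let $\mathcal C_\alpha$ be $\mathbb R^{n-2}\times\mathbb R^2$ with the metric $g_\alpha=dz^2+d\rho^2+(\alpha/2\pi)^2\rho^2d\theta^2$. Its *axis* is $\{\rho=0\}$. Its ball $\mathbb B_r$ about the origin is the Euclidean ball.

**Definition (edge points).** A point $x\in\Sigma$ is an *edge point* if there are $r_0>0$ and a nondecreasing $\omega:(0,r_0]\to(0,\frac12]$ with $\int_0^{r_0}\omega(r)\,dr/r<\infty$ such that the following holds. For every $y\in\Sigma$ near $x$ there are numbers $\alpha(y)>0$ and $c(y)$, and a homeomorphism $\Phi_y$ of $\mathbb B_{r_0}$ onto an open subset of $X$, with $\Phi_y(0)=y$. This map sends the axis into $\Sigma$ and its complement diffeomorphically into $M$, and off the axis
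$$|\Phi_y^*g-g_{\alpha(y)}|_{g_{\alpha(y)}}+|V\circ\Phi_y-c(y)|\le\omega(r)\quad\text{on }\mathbb B_r,\quad r\le r_0 .$$

The tangent cone at $y$ is then $\mathcal C_{\alpha(y)}$, so the *angle* $\alpha(y)$ is well defined.

**Theorem A.** *Suppose that $S\subset\Sigma$ is thin and that every point of $\Sigma\setminus S$ is an edge point. Then $(X,d,m)$ is RCD(K,N) if and only if $\mathrm{Ric}_N\ge K$ on $M$ and $\alpha\le2\pi$ on $\Sigma\setminus S$.*

Nothing else is assumed about the metric or the topology near $S$, not even local compactness. For $N<\infty$, the local doubling and Poincaré inequalities become conclusions.

**Corollary B.** *Suppose that $m(B\cap\{d_\Sigma<r\})=o(r^2)$ as $r\to0$ for every ball $B$. Then $X$ is RCD(K,N) if and only if $\mathrm{Ric}_N\ge K$ on $M$.*

**Corollary C.** *Let $(Y^n,g_0)$ be a closed connected Riemannian manifold and $S\subset Y$ a closed set of Hausdorff dimension less than $n-2$. Let $g$ be a smooth metric on $Y\setminus S$ with $C^{-1}g_0\le g\le Cg_0$ and $\mathrm{Ric}_g\ge Kg$. Then the completion of $(Y\setminus S,g)$ is RCD(K,n).*

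This answers [AS, Question 1.6], even with Hausdorff dimension in place of Minkowski dimension. As observed in [AS] after that question, it also lowers the Assouad codimension threshold in their removability theorem for four-dimensional Einstein metrics from $8/3$ to $2$.

**Corollary D.** *Let $(X^n,g_0)$ be a compact stratified space with an iterated edge metric. Let $g$ be a smooth metric on the regular set with $C^{-1}g_0\le g\le Cg_0$, for which the codimension-two stratum consists of edge points. Then $(X,d_g,\mathrm{vol}_g)$ is RCD(K,N) if and only if $n\le N$, $\mathrm{Ric}_g\ge Kg$, and all angles along that stratum are at most $2\pi$.*

The case $g=g_0$ is the main theorem of [BKMR]. Finally, condition (1) is optimal.

**Theorem E.** *If a gauge $\ell$ fails (1), then the axis of $\mathcal C_\alpha$ is $\ell$-null in every ball. For $\alpha>2\pi$, the space $\mathcal C_\alpha$ is flat off the axis and satisfies no RCD condition.*

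The same example shows that $o(r^2)$ cannot be replaced by $O(r^2)$ in Corollary B.

### Method

The main point is to show that the solution of $\lambda u-\Delta u=f$ is Lipschitz for $f\in C_c^\infty(M)$. The threshold $3-\frac1{n-1}$ comes from applying the refined Kato inequality to a linear equation.

We instead solve a nonlinear equation. It agrees with the linear one where $|\nabla u|\le2$, and its flux is almost bounded where $|\nabla u|$ is large. In its Bochner inequality, a cut-off $\eta$ costs essentially $\int L(|\nabla u|)|\nabla\eta|^2$, where $L$ may grow as slowly as (1) permits. Thinness makes this cost vanish. In the limit $|\nabla u|\le2$, so we have solved the linear equation after all.

Truncating an equation and then showing that the truncation is inactive is a classical device. Here it serves to make the singular set invisible.

**Notation.** Integrals and $L^p$ norms are taken with respect to $m$. We write $\operatorname{div}Y=\operatorname{tr}\nabla Y-\langle\nabla V,Y\rangle$ and $\Delta=\operatorname{div}\nabla$. The space $W^{1,2}$ consists of the $u\in L^2$ whose distributional gradient on $M$ is in $L^2$.

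## 2. Cut-off functions

For a closed set $F\subset\Sigma$ and $k\ge1$, put
$$\zeta_k^F=\min\{1,(2+k^{-1}\log d_F)_+\},$$
with $\zeta_k^\emptyset=1$. This function vanishes where $d_F\le e^{-2k}$ and equals 1 where $d_F\ge e^{-k}$. In between, $|\nabla\zeta_k^F|\le1/(kd_F)$. If $\mu\ll m$ and $\mu(\{d_F<r\})\le\sigma r^2$ for $r\le e^{-k}$, Fubini's theorem gives
$$\int|\nabla\zeta_k^F|^2d\mu\le\frac1{k^2}\Big(\sigma+2\sigma\int_{e^{-2k}}^{e^{-k}}\frac{dr}r\Big)\le\frac{3\sigma}k. \tag{2}$$

**Lemma 1.** *A closed set $S\subset\Sigma$ is thin in each of the following cases.*

(i) *$m(B\cap\{d_S<r\})=o(r^2)$ for every ball $B$.*

(ii) *$S$ is compact, $\dim_HS<n-2$, and $m(B(x,r))\le Cr^n$ for $x\in S$ and $r\le1$.*

*Proof.* (i) Fix $B$. Choose integers $0=k_0<k_1<\cdots$ such that $m(B\cap\{d_S<r\})\le4^{-j}r^2$ for $r\le e^{-k_j}$ and $j\ge1$. Put $\ell=1$ on $[0,1]$ and $\ell=2^jk_j$ on $(e^{2k_{j-1}},e^{2k_j}]$. The integral in (1) is at most $\sum_j2^{1-j}$.

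The function $\eta_j=\zeta^S_{k_j}$ has gradient at most $e^{2k_j}$. So (2) gives $\int_B|\nabla\eta_j|^2\ell(|\nabla\eta_j|)\le3\cdot2^{-j}$. Clearly $\int_B(1-\eta_j)\to0$.

(ii) Take $q>2$ with $\dim_HS<n-q$, and let $\ell(t)=\max(1,t)^{q-2}$. Cover $S$ by finitely many small balls $B(x_i,r_i)$, centred on $S$, with $\sum r_i^{n-q}$ as small as we like. For
$$\eta=\min_i\min\{1,(d(x_i,\cdot)/r_i-1)_+\},$$
the integral in the definition of thinness is at most $C\sum r_i^{n-q}$. ∎

The next lemma is the only place where the angle bound enters the proof of sufficiency. Its proof is a standard harmonic replacement argument; compare [ACM].

**Lemma 2.** *Let $x$ be an edge point.*

(i) *For some neighbourhood $U$ of $x$, $m(U\cap\{d_\Sigma<r\})=O(r^2)$.*

(ii) *Suppose that $\alpha\le2\pi$ near $x$, and that $v\in W^{1,2}$ satisfies $\Delta v=\lambda v$ on $M$ near $x$, for a constant $\lambda$. Then $\int_{U\cap\{d_\Sigma<r\}}|\nabla v|^2=O(r^2)$ for some neighbourhood $U$ of $x$.*

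*Proof.* Since $\omega\le\frac12$, each $\Phi_y$ is Lipschitz, and
$$B(y,r/2)\subset\Phi_y(\mathbb B_r)\subset B(y,2r)\qquad(r<r_0).$$
For small $\delta$, the set $\Sigma\cap B(x,2\delta)$ lies in a Lipschitz image of a bounded subset of $\mathbb R^{n-2}$. It is therefore covered by $O(r^{2-n})$ balls of radius $r$ centred on it. For $r<\delta$, the doubled balls cover $B(x,\delta)\cap\{d_\Sigma<r\}$.

It thus suffices to bound
$$e_y(r)=\Big(r^{-n}\int_{\mathbb B_r}\big(1+|dv|^2_{g_{\alpha(y)}}\big)\,d\mu_y\Big)^{1/2},\qquad \mu_y=e^{-c(y)}\mathrm{vol}_{g_{\alpha(y)}},$$
uniformly for $y\in\Sigma\cap B(x,2\delta)$ and small $r$. Here $v$ is read in the chart $\Phi_y$, and we take $v=0$ in case (i). For any fixed small $r_1$, comparison with $\int_{B(y,2r_1)}(1+|\nabla v|^2)\,dm$ bounds $e_y(r_1)$ uniformly in $y$. In case (i), $e_y$ is constant and we are done.

Consider case (ii). The axis has zero 2-capacity in $\mathbb R^n$. So in each chart $v$ is a $W^{1,2}$ weak solution, across the axis, of a uniformly elliptic equation with bounded coefficients. By De Giorgi's theorem in the chart $\Phi_x$, the function $v$ is bounded near $x$. Shrink $\delta$ and $r_1$ so that the equation and this bound hold on all the sets $\Phi_y(\mathbb B_{r_1})$.

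Fix $y$ and $r\le r_1$, and write $\alpha=\alpha(y)$. Let $h$ be the $g_\alpha$-harmonic function on $\mathbb B_r$ with $v-h\in W_0^{1,2}(\mathbb B_r)$. Test the equations of $v$ and $h$ with $v-h$. The two Dirichlet forms differ by a relative error $C\omega(r)$. Using the Euclidean Poincaré inequality for the term $\lambda v$, we obtain
$$r^{-n/2}\|d(v-h)\|_{L^2(\mathbb B_r,g_\alpha,\mu_y)}\le C(\omega(r)+r)\,e_y(r), \tag{3}$$
with $C$ independent of $y$ and $r$.

The metric $g_\alpha$ is a cone over a metric on $\mathbb S^{n-1}$. As $\alpha\le2\pi$, that metric is at most the round one, and its volume form is a constant multiple of the round volume form. Comparing Rayleigh quotients, its first nonzero eigenvalue is at least $n-1$.

By separation of variables, $h$ is therefore a constant plus an orthogonal sum of homogeneous harmonic functions of degrees at least 1. Hence $s^{-n}\int_{\mathbb B_s}|dh|^2d\mu_y$ is nondecreasing in $s$. Moreover, $h$ has no more energy than $v$ on $\mathbb B_r$. With (3) and the triangle inequality, this gives
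$$e_y(r/2)\le\big(1+C\omega(r)+Cr\big)\,e_y(r).$$
Since $\sum_i\omega(2^{-i}r_1)<\infty$, iteration gives the uniform bound. ∎

From now until the end of Section 5, $S$ is thin and $\Sigma\setminus S$ consists of edge points. In particular, $X\setminus S$ is locally compact. Let $\mathcal T$ be the set of Lipschitz functions $X\to[0,1]$ with compact support in $X\setminus S$. Put $\tau_R=\min\{1,(2-d(o,\cdot)/R)_+\}$.

**Lemma 3.** (i) *There are $\chi_i\in\mathcal T$ such that $\chi_i\to1$ on $X\setminus S$ and, for each $r>0$, $|\nabla\chi_i|\to0$ uniformly on $\{d_S\ge r\}$.*

(ii) *For every $h\in L^2\cap L^\infty$ there are Lipschitz functions $\xi_k:X\to[0,1]$, compactly supported in $M$, with $\xi_k\to1$ a.e. and $\|h\nabla\xi_k\|_2\to0$.*

*Proof.* (i) Let $\varrho=\min(1,d_S)$, and let $\hat d$ be the length metric on $X\setminus S$ with line element $ds/\varrho$. It is locally bi-Lipschitz to $d$. It is complete, because $\hat d\ge d$ and $\log\varrho$ is 1-Lipschitz for $\hat d$. By the Hopf–Rinow theorem for locally compact length spaces, its closed balls are compact. Take $\chi_i=\min\{1,(2-\hat d(o,\cdot)/i)_+\}$, which satisfies $|\nabla\chi_i|\le1/(i\varrho)$.

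(ii) Let $\xi=\tau_R\,\eta_j\,\chi_i\,\zeta_k^\Sigma$, where $\eta_j$ comes from thinness in $B=B(o,2R)$. Then $\xi$ has compact support in $M$, and
$$\|h\nabla\xi\|_2\le\frac{\|h\|_2}R+\|h\|_\infty\|\nabla\eta_j\|_{L^2(B)}+\|h\|_2\|\tau_R\eta_j\nabla\chi_i\|_\infty+\|h\|_\infty\|\chi_i\nabla\zeta^\Sigma_k\|_2 .$$
Choose $R,j,i,k$ large, in this order. For the last term use (2), Lemma 2(i) and the compactness of $\operatorname{supp}\chi_i$. This makes both the right-hand side and $\int_{B(o,R)}(1-\xi)$ arbitrarily small. A subsequence of the resulting functions converges to 1 a.e. ∎

## 3. Sobolev spaces

**Lemma 4.** *$C_c^\infty(M)$ is dense in $W^{1,2}$, and nonnegative functions have nonnegative approximations.*

*Proof.* Truncate to make $u$ bounded, multiply by the $\xi_k$ of Lemma 3(ii) with $h=u$, and mollify. ∎

The slope of a Lipschitz function on $X$ equals the norm of its gradient a.e. By lower semicontinuity and Lemma 4, the Cheeger energy of $X$ is therefore $\frac12\int|\nabla u|^2$, with domain $W^{1,2}$ and minimal relaxed gradient $|\nabla u|$. In particular it is quadratic. Its Laplacian has domain
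$$D(\Delta)=\{u\in W^{1,2}:\Delta u\in L^2\text{ as a distribution on }M\}.$$
The Sobolev-to-Lipschitz property holds because $d$ extends the length metric of $M$.

We use the Bakry–Émery characterisation of RCD spaces [AGS2, EKS, AMS], together with the equivalence of RCD\* and RCD [CM, Li]. A space with quadratic Cheeger energy and the Sobolev-to-Lipschitz property is RCD(K,N) if and only if the following two conditions hold.

**(VG)** There is $C$ such that $m(B(o,R))\le Ce^{CR^2}$ for all $R$.

**(BE)** For all $u\in D(\Delta)$ with $\Delta u\in W^{1,2}$, and all $0\le\phi\in D(\Delta)$ with $\phi,\Delta\phi\in L^\infty$,
$$\frac12\int|\nabla u|^2\Delta\phi\ \ge\ \int\phi\Big(\langle\nabla u,\nabla\Delta u\rangle+K|\nabla u|^2+\frac{(\Delta u)^2}N\Big).$$

**In the rest of this section and in Section 4, assume that $\mathrm{Ric}_N\ge K$ and $\alpha\le2\pi$.** Put $\kappa=\max(0,-K)$ and $\lambda=\kappa+1$, so that $\mathrm{Ric}_\infty+\lambda g\ge g$.

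Commuting covariant derivatives gives, for every smooth vector field $Y$,
$$\operatorname{div}(\nabla_YY)=\operatorname{tr}(\nabla Y\circ\nabla Y)+\langle Y,\nabla\operatorname{div}Y\rangle+\mathrm{Ric}_\infty(Y,Y). \tag{4}$$
Let $\mathbb H$ be the Hilbert space of $W^{1,2}_{\rm loc}$ vector fields on $M$ for which
$$\|Y\|_{\mathbb H}^2=\int\Big(|\nabla Y|^2+\mathrm{Ric}_\infty(Y,Y)+\lambda|Y|^2\Big)$$
is finite. It embeds continuously in $L^2$. Hence an $L^2$-limit of a bounded sequence in $\mathbb H$ lies in $\mathbb H$, and the norm is lower semicontinuous under such limits.

Smooth compactly supported fields are dense in $\mathbb H$. Indeed, $\min(1,T/|Y|)\,Y\to Y$ in $\mathbb H$ as $T\to\infty$, and a bounded field can be cut off using Lemma 3(ii) and then mollified. Integrating (4) therefore yields
$$\|Y\|^2_{\mathbb H}=\|\operatorname{div}Y\|_2^2+\|dY^\flat\|_2^2+\lambda\|Y\|_2^2\qquad\text{for all }Y\in\mathbb H. \tag{5}$$
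In particular, let $\xi$ be Lipschitz with compact support in $M$, and let $v$ be smooth near that support. Then
$$\|\xi\nabla v\|_{\mathbb H}\le\|\xi\Delta v\|_2+\sqrt\lambda\,\|\xi\nabla v\|_2+\big\||\nabla\xi|\,|\nabla v|\big\|_2 . \tag{6}$$

**Lemma 5.** *Let $v\in W^{1,2}$. Suppose that the distribution $\Delta v$ on $M$ is a function, square integrable on each compact subset of $X\setminus S$. Then for every $\chi\in\mathcal T$ we have $\chi\nabla v\in\mathbb H$ and*
$$\|\chi\nabla v\|_{\mathbb H}\le\|\chi\Delta v\|_2+(\sqrt\lambda+\operatorname{Lip}\chi)\,\|\nabla v\|_2 .$$

*Proof.* Let $U$ be an open neighbourhood of $\operatorname{supp}\chi$ that is relatively compact in $X\setminus S$. Put $h=1_U(\lambda-\Delta)v\in L^2$. Choose $h_i\in C_c^\infty(M)$ with $h_i\to h$ in $L^2$, and set
$$v_i=v+(\lambda-\Delta)^{-1}(h_i-h).$$
Then $v_i\to v$ in $W^{1,2}$ and $\chi\Delta v_i\to\chi\Delta v$ in $L^2$.

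On $U\cap M$ we have $(\lambda-\Delta)v_i=h_i$. So $v_i$ is smooth there, and Lemma 2(ii) applies to it at every point of $\Sigma\cap\operatorname{supp}\chi$. By compactness and (2),
$$\big\|\chi\,|\nabla\zeta_k^\Sigma|\,|\nabla v_i|\big\|_2\to0\quad\text{as }k\to\infty.$$
Apply (6) to $v_i$ with $\xi=\chi\zeta_k^\Sigma$. Let $k\to\infty$ and then $i\to\infty$. ∎

## 4. The Lipschitz estimate

**Proposition 6.** *If $f\in C_c^\infty(M)$ and $|\nabla f|\le1$, then $|\nabla(\lambda-\Delta)^{-1}f|\le2$.*

*Proof.* Fix a smooth, concave, nondecreasing function $b_0:[0,\infty)\to[0,3]$ with $b_0(t)=t$ for $t\le2$. For $0<\varepsilon<1$ put
$$b(t)=\varepsilon t+(1-\varepsilon)b_0(t),\qquad a(t)=b(t)/t,\qquad\mathcal A(Y)=a(|Y|)\,Y,$$
with $a(0)=1$. Then
$$\varepsilon\le b'\le a\le1,\qquad \min(t,2)\le b(t)\le3+\varepsilon t.$$
The map $\mathcal A$ is smooth. Its fibre derivative at $Y$ is symmetric, with eigenvalue $b'(|Y|)$ along $Y$ and eigenvalue $a(|Y|)$ on $Y^\perp$.

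**Step 1: the nonlinear equation.** We claim that there is $u=u_\varepsilon\in W^{1,2}\cap C^\infty(M)$ such that
$$\lambda u-\operatorname{div}\mathcal A(\nabla u)=f,\qquad\text{and}\qquad\chi\nabla u\in\mathbb H\ \text{ for all }\chi\in\mathcal T. \tag{7}$$
We use an iteration in the spirit of Cordes and Campanato.

The map $\mathcal N(Y)=Y-\mathcal A(Y)$ is $(1-\varepsilon)$-Lipschitz on each fibre, and it multiplies $Y$ by a scalar in $[0,1-\varepsilon]$. Put $v_0=0$, and let $v_{i+1}\in W^{1,2}$ be the weak solution of
$$\lambda v_{i+1}-\Delta v_{i+1}=f-\operatorname{div}\mathcal N(\nabla v_i).$$
This iteration contracts the norm $(\lambda\|v\|_2^2+\|\nabla v\|_2^2)^{1/2}$ by the factor $1-\varepsilon$. So $v_i$ converges in $W^{1,2}$ to a weak solution $u$ of the equation in (7). For fixed $\varepsilon$ this is a scalar, uniformly elliptic, quasilinear equation in divergence form with smooth data. Classical interior regularity [LU, Chapter 4] gives $u\in C^\infty(M)$.

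Suppose inductively that $\chi\nabla v_i\in\mathbb H$ for all $\chi\in\mathcal T$. Below, $C$ may depend on $\chi$, $\varepsilon$ and $f$, but not on $i$. The two properties of $\mathcal N$ show that the integrand of the squared $\mathbb H$-norm of $\mathcal N(Y)$ is at most $(1-\varepsilon)^2$ times that of $Y$. Since $\|\nabla v_i\|_2$ is bounded, it follows that
$$\|\chi\mathcal N(\nabla v_i)\|_{\mathbb H}\le(1-\varepsilon)\|\chi\nabla v_i\|_{\mathbb H}+C.$$
By (5), $\|\chi\operatorname{div}\mathcal N(\nabla v_i)\|_2$ satisfies the same bound with a larger $C$. Hence so does $\|\chi\Delta v_{i+1}\|_2$. Lemma 5 now gives $\chi\nabla v_{i+1}\in\mathbb H$ and
$$\|\chi\nabla v_{i+1}\|_{\mathbb H}\le(1-\varepsilon)\|\chi\nabla v_i\|_{\mathbb H}+C.$$
So these norms stay bounded, and (7) follows.

Write $w=w_\varepsilon=|\nabla u|$ and $E=\|f\|_2^2$. Testing the equation with $u$ gives $\|u\|_2^2\le E$ and $\int w\,b(w)\le E$. Therefore
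$$\int_{\{w>1\}}w\le E,\qquad\varepsilon\int w^2\le E,\qquad\int b(w)^2\le E. \tag{8}$$

**Step 2: a differential inequality.** Let $A$ be the fibre derivative of $\mathcal A$ at $\nabla u$. We claim that
$$\operatorname{div}(A\nabla w)\ge w-1\quad\text{on }\{w>0\}. \tag{9}$$
Apply (4) to $Z=\mathcal A(\nabla u)$. We have $\nabla Z=A\circ\nabla^2u$ and $\nabla_ZZ=b(w)A\nabla w$. So the left-hand side of (4) is
$$b(w)\operatorname{div}(A\nabla w)+b'(w)\langle A\nabla w,\nabla w\rangle .$$
Take an orthonormal basis with $e_1=\nabla u/w$. In it $A$ is diagonal, with entries $A_1=b'(w)$ and $A_j=a(w)$ for $j>1$. Also $w_j=u_{1j}$. Thus
$$\operatorname{tr}(\nabla Z\circ\nabla Z)=\sum_{i,j}A_iA_ju_{ij}^2\ \ge\ A_1\sum_jA_ju_{1j}^2=b'(w)\langle A\nabla w,\nabla w\rangle .$$
Since $\operatorname{div}Z=\lambda u-f$ and $|Z|=b(w)\le w$, we also have
$$\langle Z,\nabla\operatorname{div}Z\rangle\ge b(w)(\lambda w-1),\qquad\mathrm{Ric}_\infty(Z,Z)\ge-\kappa\,b(w)\,w.$$
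Adding these inequalities and dividing by $b(w)$ proves (9).

**Step 3: an integral inequality.** Let $\psi$ be a nondecreasing Lipschitz function on $[0,\infty)$ that vanishes on $[0,1]$. Suppose that $\psi^2\le G\psi'$ a.e. on $(1,\infty)$, where $G$ is Borel and $0\le G(t)\le t^2$. We claim that
$$\int\eta^2\psi(w)(w-1)\le\int_{\{w>1\}}a(w)\,G(w)\,|\nabla\eta|^2 \tag{10}$$
for a Lipschitz function $\eta:X\to[0,1]$ in each of two cases:

(a) $\eta$ has compact support in $M$;

(b) $\psi$ is bounded, and $\eta$ vanishes on $\{d_S<r\}$ for some $r>0$.

In case (a), test (9) with $\eta^2\psi(w)$. The Cauchy–Schwarz inequality for $A$ gives, a.e. on $\{w>1\}$,
$$-\eta^2\psi'(w)\langle A\nabla w,\nabla w\rangle-2\eta\psi(w)\langle A\nabla w,\nabla\eta\rangle\le G(w)\langle A\nabla\eta,\nabla\eta\rangle .$$
Since $A\le a(w)\,\mathrm{Id}$, this proves (10).

In case (b), suppose first that $\eta\in\mathcal T$, and test (9) with $\zeta_k^\Sigma\eta^2\psi(w)$. There is one additional term, bounded by
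$$\|\psi\|_\infty\,\|\eta\nabla^2u\|_2\,\|\eta\nabla\zeta_k^\Sigma\|_2 .$$
It tends to 0 as $k\to\infty$, by (7), Lemma 2(i) and (2). For general $\eta$, apply this to $\eta\chi_i$, with $\chi_i$ from Lemma 3(i). We can let $i\to\infty$ because $a(w)G(w)\le w^2\in L^1$ and $\|\eta\nabla\chi_i\|_\infty\to0$. This proves the claim.

Taking $\psi=(t-1)_+$ and $G=t^2$ in case (a) gives $\int\eta^2(w-1)_+^2\le E\|\nabla\eta\|_\infty^2$. Consequently
$$\sup_\varepsilon\|w_\varepsilon\|_{L^2(Q)}<\infty\quad\text{for every compact }Q\subset M. \tag{11}$$

**Step 4: removing the thin set.** We show that
$$(w_\varepsilon-2)_+\to0\quad\text{in }L^1_{\rm loc}(M)\text{ as }\varepsilon\to0. \tag{12}$$
Fix a compact set $Q\subset M$ and $R\ge1$ with $Q\subset B(o,R)$. Let $\ell$ and $\eta_j$ be given by thinness in $B=B(o,2R)$. For $t\ge1$ put
$$\Lambda=1+8\int_1^\infty\frac{ds}{s\,\ell(s)},\qquad L(t)=\min\{\Lambda\,\ell(t^{1/8}),\,t^{1/2}\},\qquad I(t)=\int_t^\infty\frac{ds}{sL(s)} .$$
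Then $1\le L(t)\le t^{1/2}$ and $I(t)\le I(1)\le3$. Define
$$\psi(t)=\frac{\min(t-1,1)}{1+I(t)}\quad\text{for }t\ge1,\qquad\psi=0\text{ on }[0,1].$$
This function is Lipschitz and bounded. It satisfies $\psi\ge\frac14$ on $[2,\infty)$ and $\psi^2\le tL(t)\psi'$ a.e. on $(1,\infty)$.

Apply case (b) of (10) with $G=tL(t)$ and $\eta=\tau_R\eta_j$. Since $aG=bL$, we get
$$\frac14\int_Q\eta_j^2(w-2)_+\le\int_{\{w>1\}}\big(3L(w)+\varepsilon w^{3/2}\big)|\nabla\eta|^2. \tag{13}$$
By (8) and Cauchy–Schwarz, $\varepsilon\int_{\{w>1\}}w^{3/2}\le\sqrt\varepsilon\,E$. So the second term on the right tends to 0 with $\varepsilon$, for fixed $j$ and $R$.

For the first term we use the inequality
$$s^2L(t)\le R^{-2}t+\Lambda\,\ell(R)\,s^2\ell(s)\qquad(s\ge0,\ t\ge1). \tag{14}$$
If $s^2\le R^{-2}t^{1/2}$, it follows from $L(t)\le t^{1/2}$. Otherwise $t^{1/8}<(Rs)^{1/2}\le\max(R,s)$, and then $L(t)\le\Lambda\ell(R)\ell(s)$.

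Now $|\nabla\eta|^2\le2R^{-2}+2\cdot1_B|\nabla\eta_j|^2$. Using (8), $L(w)\le w$, and (14) with $s=|\nabla\eta_j|$ and $t=w$, we obtain
$$\int_{\{w>1\}}L(w)|\nabla\eta|^2\le\frac{4E}{R^2}+2\Lambda\,\ell(R)\int_B|\nabla\eta_j|^2\ell(|\nabla\eta_j|).$$
The last integral does not depend on $\varepsilon$ and tends to 0 as $j\to\infty$. By (11), also $\int_Q(1-\eta_j^2)w_\varepsilon\to0$ as $j\to\infty$, uniformly in $\varepsilon$. Letting $\varepsilon\to0$ and then $j\to\infty$ in (13), we find
$$\limsup_{\varepsilon\to0}\int_Q(w_\varepsilon-2)_+\le\frac{48E}{R^2}.$$
Since $R$ can be arbitrarily large, (12) follows.

**Step 5: the limit solves the linear equation.** By the energy bounds and (11), along a sequence $\varepsilon\to0$ the functions $u_\varepsilon$ converge weakly to some $u_0$, both in $L^2$ and in $W^{1,2}_{\rm loc}(M)$. The fields $\mathcal A(\nabla u_\varepsilon)$ are bounded in $L^2$ by (8), and
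$$|\nabla u_\varepsilon-\mathcal A(\nabla u_\varepsilon)|=w_\varepsilon-b(w_\varepsilon)\le(w_\varepsilon-2)_+ .$$
By (12), they therefore converge weakly in $L^2$ to $\nabla u_0$.

Hence $u_0\in W^{1,2}$ and $\lambda u_0-\Delta u_0=f$ on $M$. By the description of $D(\Delta)$, this means $u_0=(\lambda-\Delta)^{-1}f$. Finally, (12) and the convexity of $Y\mapsto(|Y|-2)_+$ give $|\nabla u_0|\le2$. ∎

## 5. Proof of Theorem A

### Sufficiency

Assume that $\mathrm{Ric}_N\ge K$ and $\alpha\le2\pi$.

*Proof of (BE).* We follow the pattern of [BKMR, H], with resolvents in place of eigenfunctions. First let $u=(\lambda-\Delta)^{-1}f$ with $f\in C_c^\infty(M)$. Then $u$ is smooth, and it is bounded by the Markov property. By Proposition 6, $|\nabla u|\in L^2\cap L^\infty$.

Apply (6) with the cut-offs of Lemma 3(ii) for $h=|\nabla u|$. This shows that $\nabla u\in\mathbb H$. Hence $\nabla^2u\in L^2$ and $|\nabla u|^2\in W^{1,2}$. On $M$ we have the classical Bochner inequality
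$$\tfrac12\Delta|\nabla u|^2\ge F:=\langle\nabla u,\nabla\Delta u\rangle+K|\nabla u|^2+(\Delta u)^2/N,$$
and $F\in L^2$ because $\Delta u=\lambda u-f$. Therefore
$$-\frac12\int\langle\nabla|\nabla u|^2,\nabla\phi\rangle\ge\int F\phi$$
for all $0\le\phi\in C_c^\infty(M)$. By Lemma 4 the same holds for all $0\le\phi\in W^{1,2}$. This gives (BE) for $u$.

Now let $u\in D(\Delta)$ with $\Delta u\in W^{1,2}$. Approximate $(\lambda-\Delta)u$ in $W^{1,2}$ by functions $f_i\in C_c^\infty(M)$. Then $u_i=(\lambda-\Delta)^{-1}f_i$ satisfies $u_i\to u$ and $\Delta u_i\to\Delta u$ in $W^{1,2}$. Every term of (BE) passes to the limit.

*Proof of (VG).* This is trivial if $m(X)<\infty$. In general we use the argument behind Wang's log-Harnack inequality [W]; see also [P] on the role of this condition.

Let $P_t$ be the heat semigroup. For $v\in W^{1,2}$ and $0\le\phi\in C_c^\infty(M)$, differentiate $s\mapsto\int P_s\phi\,|\nabla P_{t-s}v|^2$ and use (BE). This gives the usual estimate
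$$|\nabla P_tv|^2\le e^{2\kappa t}P_t|\nabla v|^2. \tag{15}$$

Fix a nonzero $f_0\in C_c^\infty(M)$ with $0\le f_0\le1$. Since $M$ is connected, $p:=P_2f_0(o)>0$. For $T>0$ and $s\in[1,2]$ put
$$f=e^{Tf_0}-1,\qquad v_s=\log(1+P_{2-s}f),\qquad h_s=P_sv_s .$$
By (15), $|\nabla v_s|\in L^2\cap L^\infty$. So $v_s\in D(\Delta)$ and $\partial_sv_s+\Delta v_s=-|\nabla v_s|^2$.

The curve $s\mapsto P_{s-1/2}v_s$ is $C^1$ in $L^2$, and $P_{1/2}:L^2\to C^\infty(M)$ is continuous. So $h$ is $C^1$ on $[1,2]\times M$. With $c=e^{-4\kappa}$, (15) gives
$$\partial_sh_s=-P_s|\nabla v_s|^2\le-c\,|\nabla h_s|^2 .$$

Join $y\in B(o,R)\cap M$ to $o$ by a smooth curve $\gamma:[1,2]\to M$ of speed at most $R$. Then
$$\frac d{ds}h_s(\gamma(s))\le-c|\nabla h_s|^2+R|\nabla h_s|\le\frac{R^2}{4c}.$$
Using $\log(1+t)\le t$, we obtain
$$Tp=h_2(o)\le h_1(y)+\frac{R^2}{4c}\le P_2f(y)+\frac{R^2}{4c}.$$
Choose $T=(1+R^2/(4c))/p$. Then $P_2f\ge1$ a.e. on $B(o,R)$, and so
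$$m(B(o,R))\le\|f\|_1\le e^T\,m(\operatorname{supp}f_0).$$
This is (VG). Hence $X$ is RCD(K,N).

### Necessity

Assume that $X$ is RCD(K,N). Taking $u,\phi\in C_c^\infty(M)$ in (BE) gives the pointwise Bochner inequality for all smooth functions on $M$. Prescribing the gradient and Hessian of $u$ at a point then gives $N\ge n$ and $\mathrm{Ric}_N\ge K$, as usual.

For the angle we use tangent cones, as in [BKMR]. Let $x$ be an edge point of angle $\alpha$. Through the chart $\Phi_x$, the spaces $(X,d/r,e^{c(x)}r^{-n}m,x)$ converge to $\mathcal C_\alpha$ in the pointed measured Gromov–Hausdorff sense as $r\to0$. By stability [GMS], $\mathcal C_\alpha$ is RCD(0,∞).

On an RCD(0,∞) space, $\operatorname{Lip}(P_th)\le(2t)^{-1/2}\|h\|_\infty$ for $h\in L^2\cap L^\infty$ [AGS1]. The formula $u=\int_0^\infty e^{-t}P_t(u-\Delta u)\,dt$ then shows that every $u\in D(\Delta)$ with $u,\Delta u\in L^\infty$ is Lipschitz.

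Let $\sigma\in C_c^\infty(\mathbb R)$ equal 1 near 0, and put
$$u=\sigma(|z|)\,\sigma(\rho)\,\rho^{2\pi/\alpha}\cos\theta .$$
The function $\rho^{2\pi/\alpha}\cos\theta$ is harmonic off the axis. So $u\in W^{1,2}$, and both $u$ and $\Delta u$ are bounded with bounded support. By Lemma 4 applied to $\mathcal C_\alpha$, we have $u\in D(\Delta)$. Hence $u$ is Lipschitz, which forces $\alpha\le2\pi$. ∎

## 6. The corollaries and sharpness

**Proof of Corollary B.** Apply Lemma 1(i) and Theorem A with $S=\Sigma$. ∎

**Proof of Corollary C.** The closed set $S$ has zero $(n-1)$-dimensional Hausdorff measure. Hence $Y\setminus S$ is connected, and its intrinsic $g_0$-distance is the restriction of $d_{g_0}$. The completion for $g$ is therefore bi-Lipschitz to $Y$, with comparable measure and with $\Sigma=S$. Apply Lemma 1(ii) and Theorem A. ∎

**Proof of Corollary D.** By [BKMR, Section 1], $X$ is the completion of its connected regular set for $g_0$, and its volume is Ahlfors $n$-regular. Both facts persist for $g$. The union $S$ of the strata of dimension at most $n-3$ is compact and has Hausdorff dimension at most $n-3$. It is thin by Lemma 1(ii), so Theorem A applies.

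It remains to see that $g=g_0$ is allowed. Along the codimension-two stratum, $g_0$ differs from the model $\pi^*h+d\rho^2+\rho^2k$ by $O(r^\gamma)$ at scale $r$, for some $\gamma>0$. Freeze the coefficients of this model at a point $y$ of the stratum. Make a linear change of the coordinates along the stratum, and parametrise the link proportionally to arc length. The model then equals $g_{\alpha(y)}+O(r)$ on $\mathbb B_r$, locally uniformly in $y$. So these points are edge points, with $\omega(r)=Cr^{\min(\gamma,1)}$. ∎

**Proof of Theorem E.** The last assertion follows from Theorem A.

If (1) fails, then $\sum_k1/\ell(2^k)=\infty$. Given $j\ge1$, choose $J>j$ such that $\sigma:=\sum_{k=j}^J1/\ell(2^k)\ge j$. For $k\ge j$ put
$$a_k=\frac1{\sigma\,\ell(2^k)},\qquad\rho_k=\sum_{i\ge k}a_i2^{-i}.$$
The $a_k$ are nonincreasing and $\sum_{k=j}^Ja_k=1$. Hence $0<\rho_k\le2a_k2^{-k}$, and $\rho_j\le2^{1-j}$.

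Let $\eta_j$ be the continuous function of $\rho$ that vanishes for $\rho\le\rho_{J+1}$, has slope $2^k$ on $[\rho_{k+1},\rho_k]$ for $j\le k\le J$, and equals 1 for $\rho\ge\rho_j$. For every ball $B$ we have $\int_B(1-\eta_j)\to0$, and
$$\int_B|\nabla\eta_j|^2\ell(|\nabla\eta_j|)\le C_B\sum_{k=j}^J\rho_k^2\,4^k\,\ell(2^k)\le4C_B\sum_{k=j}^Ja_k^2\,\ell(2^k)=\frac{4C_B}\sigma\longrightarrow0.$$
So the axis is $\ell$-null in $B$. ∎

## References

- [ACM] K. Akutagawa, G. Carron, R. Mazzeo, *Hölder regularity of solutions for Schrödinger operators on stratified spaces*, J. Funct. Anal. 269 (2015).
- [AGS1] L. Ambrosio, N. Gigli, G. Savaré, *Metric measure spaces with Riemannian Ricci curvature bounded from below*, Duke Math. J. 163 (2014).
- [AGS2] L. Ambrosio, N. Gigli, G. Savaré, *Bakry–Émery curvature-dimension condition and Riemannian Ricci curvature bounds*, Ann. Probab. 43 (2015).
- [AMS] L. Ambrosio, A. Mondino, G. Savaré, *Nonlinear diffusion equations and curvature conditions in metric measure spaces*, Mem. Amer. Math. Soc. 262 (2019).
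- [AS] G. Antonelli, G. Székelyhidi, *Removability of non-isolated singularities for Einstein metrics and RCD spaces*, arXiv:2609.01464.
- [BKMR] J. Bertrand, C. Ketterer, I. Mondello, T. Richard, *Stratified spaces and synthetic Ricci curvature bounds*, Ann. Inst. Fourier 71 (2021).
- [CM] F. Cavalletti, E. Milman, *The globalization theorem for the curvature-dimension condition*, Invent. Math. 226 (2021).
- [dBS] M. de Borbon, C. Spotti, *SNC Kähler–Einstein metrics and RCD spaces*, arXiv:2601.18741.
- [DWWW] X. Dai, C. Wang, L. Wang, G. Wei, *Singular metrics with nonnegative scalar curvature and RCD*, arXiv:2412.09185.
- [EKS] M. Erbar, K. Kuwada, K.-T. Sturm, *On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces*, Invent. Math. 201 (2015).
- [GMS] N. Gigli, A. Mondino, G. Savaré, *Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows*, Proc. Lond. Math. Soc. 111 (2015).
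- [H] S. Honda, *Bakry–Émery conditions on almost smooth metric measure spaces*, Anal. Geom. Metr. Spaces 6 (2018).
- [HS] S. Honda, S. Sun, *From almost smooth spaces to RCD spaces*, arXiv:2502.20998.
- [KWW] M. Khuri, J. Wang, J. Wang, *Riemannian positive mass theorem in all dimensions in the presence of low-codimension singularities*, arXiv:2606.23529.
- [Li] Z. Li, *The globalization theorem for CD(K,N) on locally finite spaces*, Ann. Mat. Pura Appl. 203 (2024).
- [LU] O. Ladyzhenskaya, N. Ural'tseva, *Linear and Quasilinear Elliptic Equations*, Academic Press, 1968.
- [P] M. Picerni, *On the volume growth assumption in the Eulerian definition of RCD spaces*, arXiv:2611.22383.
- [W] F.-Y. Wang, *Harnack inequalities on manifolds with boundary and applications*, J. Math. Pures Appl. 94 (2010).
- [WWX] J. Wang, J. Wang, Z. Xie, *$L^\infty$-metrics on tori and Schoen's conjecture*, arXiv:2606.21325.
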